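\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts}
\usepackage[mathscr]{euscript}

\swapnumbers
\numberwithin{equation}{section}
\makeatletter
\let\c@subsection\c@equation
\makeatother

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem*{main-theorem}{Main Theorem}
\theoremstyle{remark}
\newtheorem{exam}[subsection]{Example}

\newcommand{\dfn}{\textbf}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Cts}{\mathscr{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\mm}{/\!\!/}
\newcommand{\ol}{\overline}
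\newcommand{\ra}{\rightarrow}
\newcommand{\TMF}{\mathit{TMF}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\id}{id}

\title[Morava $E$-theory has four cells]{Morava $E$-theory is a $K(n)$-local commutative ring with four cells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every Morava $E$-theory with finite residue field has a presentation, as a $K(n)$-local $E_\infty$-ring, with one invertible generator and one relation. This gives a cell structure with four cells, which at odd primes is the least possible number. Higher real $K$-theories and $K(2)$-local $\TMF$ have cell structures with eight cells.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Cell structures on commutative ring spectra}

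Fix a prime $p$ and a height $n\geq1$. Throughout, a \dfn{ring spectrum} is a $K(n)$-local $E_\infty$-ring, and $\Map$ is the space of $E_\infty$-maps. Smash products (written $\otimes$), colimits and free algebras are $K(n)$-localized, and $\Sph$ is the $K(n)$-local sphere.

Given a ring spectrum $C$ and a class $f\in\pi_{d-1}C$, let $C\mm f$ be the universal $C$-algebra with a nullhomotopy of $f$. We say that it is obtained from $C$ by \dfn{attaching a $d$-cell}. When $f=0$ this adjoins a free generator of degree $d$. A \dfn{cell structure with $r$ cells} on $B$ is a sequence of cell attachments
\[
\Sph=C_0\ra C_1\ra\cdots\ra C_r\simeq B.
\]

\begin{exam}\label{exam:unit}
The free ring spectrum $\Sph\{u^{\pm1}\}$ on a unit of even degree has a cell structure with three cells, namely $\Sph\{u,v\}\mm(uv-1)$. Indeed, for a given $u$, the space of pairs consisting of $v$ and a path from $uv$ to $1$ is contractible if $u$ is a unit, and is empty otherwise.
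\end{exam}

\subsection{Cell structures on Morava $E$-theory}

Each cell brings with it the homology of all the symmetric groups, so there is no evident reason for a naturally occurring ring spectrum to have a finite cell structure. Hopkins \cite{Hop14} found that at height one this does happen. At the prime $2$, each of $L_{K(1)}KO$ and $L_{K(1)}\mathit{tmf}$ has a cell structure with two cells, the first of which is attached along $\zeta\in\pi_{-1}\Sph$.

This leaves the problem of whether the corresponding spectra at heights $n\geq2$ have finite cell structures at all. These spectra are the Morava $E$-theories $E(k,\Gamma)$ of \cite{GH04}, associated to a formal group $\Gamma$ of height $n$ over a finite field $k$, together with their homotopy fixed points under finite groups, and $L_{K(2)}\TMF$. Hopkins's method rests on explicit calculation with $\theta$-algebras. At higher heights, the number of polynomial generators of weight $p^d$ in a free algebra grows exponentially with $d$, and a relation has to account for all of them.

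\subsection{The main theorem}

The answer is affirmative, and the number of cells does not depend on the height.

\begin{main-theorem}
Let $\Gamma$ be a formal group of height $n$ over a finite field $k$ of characteristic $p$. There is a class $f\in\pi_0\Sph\{u^{\pm1}\}$, where $|u|=2$, such that
\[
E(k,\Gamma)\simeq\Sph\{u^{\pm1}\}\mm f.
\]
Thus $E(k,\Gamma)$ has a cell structure with four cells. If $p$ is odd, it has no cell structure with fewer.
\end{main-theorem}

The proof is completed in \eqref{subsec:proof}.

\subsection{A consequence and a complement}

\textit{Maps out of $E$-theory.} The class $f$ defines an operation from the units of $\pi_2C$ to $\pi_0C$, natural in the ring spectrum $C$. By the theorem, $\Map(E(k,\Gamma),C)$ is the space of pairs consisting of a unit $u$ of degree $2$ and a nullhomotopy of $f(u)$. In particular, $C$ admits an $E(k,\Gamma)$-algebra structure if and only if the single equation $f(u)=0$ has a solution in its homotopy groups.

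\textit{Fixed point spectra.} For a finite field $k\supseteq\F_{p^n}$, let $E_k$ be the $E$-theory of the Honda formal group over $k$. Its automorphism group $G_k$ contains $\Z_p^\times$ as a central subgroup. In \S\ref{sec:eo} we prove the following.

\begin{thm}\label{thm:eo}
Let $H_1,\dots,H_r\leq G_k$ be finite subgroups which all have the same intersection with $\Z_p^\times$. Then $\prod_iE_k^{hH_i}$ has a cell structure with eight cells. In particular, this holds for every higher real $K$-theory $E_k^{hH}$, and for $L_{K(2)}\TMF$ at every prime.
\end{thm}

These are existence theorems: unlike Hopkins's relations, ours are not given by formulas. We do not determine the least number of cells in \eqref{thm:eo}, or for $E(k,\Gamma)$ at $p=2$.

\subsection{Sketch of the proof}

Let $E$ be the Morava $E$-theory over $\ol\F_p$, with automorphism group $G$, and let $A=\Sph\{u^{\pm1}\}$. We view the completed $E$-homology $R$ of $A$ as a ring of $\pi_0E$-valued functions on the set $X$ of units in $\pi_2E$. By the cofreeness theorem of Burklund, Schlank, and Yuan, $X$ is also the set of $\ol\F_p$-points of the reduction $\ol R$ of $R$. The group $G$ acts freely on geometric points of $\ol R$ \eqref{prop:stabilizer}, so that Galois descent applies and $\pi_0A=R^G$. A suitable unit of $E(k,\Gamma)$ identifies the set of maps $E(k,\Gamma)\ra E$ with a $G$-orbit $Y\subset X$ \eqref{prop:generator}. We need an invariant function $f$ such that the power operations applied to $f$ cut out $Y$ transversally in $\Spec\ol R$.

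Having the correct derivative along $Y$ is not enough, since the implicit function theorem is not available for such functions. We therefore also impose a Lipschitz condition with respect to the Witt filtration of $\pi_0E$. Functions satisfying both conditions are called \emph{admissible}. They exist \eqref{prop:admissible-exists} because a fixed $p$-power map contracts the Witt filtration \eqref{prop:witt}. An admissible function cuts out $Y$ locally \eqref{prop:local}, but may have other zeros.

To remove these, we construct a power operation which is divisible by a given power of $p$ and has no fixed point on $\pi_0E$ \eqref{prop:no-fixed}. Subtracting it from $f$, with a cutoff near $Y$, is a small perturbation which removes all zeros from a given closed set disjoint from $Y$ \eqref{prop:dense}. Baire's theorem then supplies the relation.

The lower bound comes from the action of $\Z_p^\times$ on the set of maps from a two-cell ring spectrum to $E$ (\S\ref{sec:lower}).

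\subsection{Historical remarks}

The closest earlier work is that of Hopkins cited above, and that of Laures \cite{Lau04}, who obtained $L_{K(1)}\mathit{tmf}$ by attaching cells to string bordism. Descriptions of a different kind are given by Snaith's theorem on $KU$ \cite{Sna81}, by Westerland's analogue at higher heights \cite{Wes17}, and by Lurie's construction of $E$-theory through orientations \cite{Lur18}. We know of no earlier finite cell structure on a Morava $E$-theory of height at least $2$.

We use the theory of power operations due to Strickland \cite{Str98} and Rezk \cite{Rez09}. The cofreeness theorem and the Witt filtration are from \cite{BSY22}. Rezk found cofreeness independently \cite{Rez26a} and has studied the filtration further \cite{Rez26b}. The operation $\delta$ of \eqref{subsec:delta} is a renormalization of the $p$-derivation of Carmeli, Schlank, and Yanovski \cite{CSY22}. In \S\ref{sec:eo} we use Mather's mapping torus trick \cite{Mat65}.

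\section{Power operations and the Witt filtration}

In this section we recall the structure of power operations. We then prove the two facts about them which drive the argument, \eqref{prop:witt}(4) and \eqref{prop:no-fixed}.

\subsection{Notation}

Let $\kappa=\ol\F_p$, and let $\Gamma_0$ be the Honda formal group of height $n$ over $\F_p$. The letter $L$ always denotes an algebraically closed extension of $\kappa$. We write
\[
E_L=E(L,\Gamma_0),\qquad \OO_L=\pi_0E_L=W(L)[\![u_1,\dots,u_{n-1}]\!],
\]
and put $E=E_\kappa$, $\OO=\OO_\kappa$, and $\m=(p,u_1,\dots,u_{n-1})$. An overline denotes reduction modulo $\m$, and $E_*^\vee Z=\pi_*(E\otimes Z)$.

The endomorphism ring of $\Gamma_0$ over $\kappa$ is the maximal order $\OO_D$ in a division algebra of dimension $n^2$ over $\Q_p$. Let $S=\OO_D^\times$ and $G=S\rtimes\Gal(\kappa/\F_p)$. By \cite{GH04}, maps between Morava $E$-theories correspond to pairs consisting of a field embedding and an isomorphism of formal groups. In particular, $G$ acts on $E$ and $S$ acts on $E_L$, and every map $E\ra E_L$ is carried to the standard one by an automorphism of $E_L$.

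\subsection{Operations}

An \dfn{operation of weight $m$} is an element of the finite free $\OO$-module $T_m=E_0^\vee B\Sigma_m$. It acts naturally on $\pi_0$ of $E$-algebras. The ring $T=\bigoplus T_m$ is the free algebra on one generator for Rezk's monad $\TT$, and its $\m$-adic completion is $\pi_0$ of the free $E$-algebra on a class of degree $0$. That algebra has no odd homotopy. We use the following properties \cite{Str98}, \cite{Rez09}.
\begin{enumerate}
\item[(P1)] Weights add under products and multiply under composition. An operation of positive weight sends $0$ to $0$. Conjugation by $G$ preserves operations and their weights.
\item[(P2)] If $\phi$ has weight $m>0$, there are identities
\begin{align*}
\phi(r+r')&=\phi(r)+\phi(r')+\textstyle\sum_i\phi_i'(r)\phi_i''(r'),\\
\phi(rr')&=\textstyle\sum_i\psi_i'(r)\psi_i''(r').
\end{align*}
Here $\phi_i'$ and $\phi_i''$ have positive weights with sum $m$, while $\psi_i'$ and $\psi_i''$ both have weight $m$.
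\item[(P3)] The ring $\ol T$ is polynomial over $\kappa$ on the reductions of operations $z_\alpha$ whose weights are powers of $p$. There are finitely many of each weight.
\item[(P4)] For $d\geq1$, the module $T_{p^d}$ is spanned by $p$-fold products of operations of weight $p^{d-1}$, together with composites $\phi\circ\psi$ where $\phi$ has weight $p$ and $\psi$ has weight $p^{d-1}$.
\end{enumerate}
The last property holds because $\Sigma_{p^{d-1}}\wr\Sigma_p$ has index prime to $p$ in $\Sigma_{p^d}$.

\begin{thm}[Cofreeness, {\cite[Thm.\ 3.4]{BSY22}}, \cite{Rez26a}]\label{thm:cofree}
For every $\TT$-algebra $\Lambda$, reduction modulo $\m$ is a bijection from $\TT$-algebra maps $\Lambda\ra\OO_L$ to $\kappa$-algebra maps $\ol\Lambda\ra L$.
\end{thm}

In particular $\OO_L\approx\Hom_\kappa(\ol T,L)$.

\subsection{The Witt filtration}\label{subsec:witt}

For $d\geq0$, let
\[
I_d=\{\,r\in\OO\mid\phi(r)\in\m\text{ for all $\phi$ of weight $m$ with }0<m<p^d\,\}.
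\]
Thus $I_0=\OO$ and $I_1=\m$. By (P3) it suffices to test the condition on the $z_\alpha$. By (P1) and (P2), $I_d$ is a $G$-stable ideal. An induction on weight using the first identity of (P2) shows that $r\equiv r'\bmod I_d$ if and only if $\phi(r)\equiv\phi(r')\bmod\m$ for all $\phi$ of weight less than $p^d$.

Parts (1)--(3) of the next proposition are basic properties of this filtration; compare \cite{BSY22}, \cite{Rez26b}.

\begin{prop}\label{prop:witt}\mbox{}
\begin{enumerate}
\item The ideals $I_d$ define the $\m$-adic topology on $\OO$.
\item If $\phi$ has weight at most $p^e$ and $r\equiv r'\bmod I_{d+e}$, then $\phi(r)\equiv\phi(r')\bmod I_d$.
\item We have $pI_d\subseteq I_{d+1}$.
\item There is an integer $c\geq1$ such that, for all $d\geq1$, if $r\equiv r'\bmod I_d$ then $r^{p^c}\equiv (r')^{p^c}\bmod I_{d+1}$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The linear form $\phi\mapsto\ol{\phi(r)}$ on $T_m$ is the total $m$th power of $r$, viewed in the finite local $\kappa$-algebra $E^0B\Sigma_m/\m$. It is multiplicative in $r$, and is nilpotent when $r\in\m$ and $m>0$. So $I_d$ contains a power of each generator of $\m$, and is open. By \eqref{thm:cofree} we have $\bigcap I_d=0$. Chevalley's lemma on complete Noetherian local rings now shows that each $\m^N$ contains some $I_d$.

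(2) If $\psi$ has weight less than $p^d$, then $\psi\circ\phi$ has weight less than $p^{d+e}$.

(3) If $\eta\in I_d$ and $\phi$ has weight $p^d$, then (P2) gives $\phi(p\eta)\equiv p\phi(\eta)\equiv0\bmod\m$.

(4) Choose $c$ so that $\m^{p^c}\subseteq I_2$. Let $\eta\in I_d$, and let $\psi$ have weight $p^{d-1}$. By the second identity of (P2), $\psi(\eta^{p^c})$ is a sum of products of $p^c$ factors $\psi'(\eta)$, with each $\psi'$ of weight $p^{d-1}$. Thus $\psi(\eta^{p^c})\in\m^{p^c}\subseteq I_2$. By (P4), every operation of weight $p^d$ therefore carries $\eta^{p^c}$ into $\m$, so that $\eta^{p^c}\in I_{d+1}$. Since $(r+\eta)^{p^c}-r^{p^c}$ lies in the ideal $(p\eta,\eta^{p^c})$, the claim follows from (3).
\end{proof}

\subsection{An operation without fixed points}\label{subsec:delta}

The $K(n)$-local Tate construction for $C_p$ vanishes \cite{HS96}, so the transfer $\Sph\otimes BC_{p+}\ra\Sph$ has a section $\sigma$. For any ring spectrum $C$ and $r\in\pi_0C$, let $P(r)\in C^0BC_p$ be the total power. Following \cite[\S4]{CSY22}, let $\alpha(r)=P(r)\circ\sigma\in\pi_0C$. The addition formula for $P$ gives
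\[
\alpha(r+r')=\alpha(r)+\alpha(r')+\sum_{0<i<p}\tfrac1p\tbinom pi r^i(r')^{p-i}.
\]
Let $\gamma=\alpha(1)\in\pi_0\Sph$, and define
\[
\delta(r)=\frac{\alpha(r)-\gamma r^p}{p\gamma-1}.
\]
This is natural for \emph{all} maps of ring spectra, and on $E$-algebras it is an operation of weight $p$. The function $r^p+p\delta(r)=(p\alpha(r)-r^p)/(p\gamma-1)$ is additive.

For a Teichm\"uller representative $[a]\in W(\kappa)^\times$, the element $P([a])$ is a root of unity of order prime to $p$ in the local ring $E^0BC_p$. It therefore equals the constant $[a]^p$, and so $\delta([a])=0$. By additivity, $r^p+p\delta(r)$ is the Frobenius on $W(\kappa)$. That is, $\delta$ restricts to the usual $p$-derivation on $W(\kappa)\subseteq\OO$.

By a \dfn{$\delta$-polynomial} we mean an integer polynomial in $r,\delta r,\delta^2r,\dots$. By \cite{Joy85} there are $\delta$-polynomials $\omega_i$ such that, for $r\in W(\kappa)$, the residue $\ol{\omega_i(r)}$ is the $i$th Witt component of $r$.

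\begin{prop}\label{prop:no-fixed}
For each $N\geq1$ there are a $\delta$-polynomial $h$ and an integer $M\geq1$ such that
\[
r-p^Nh(r)\notin\m^M\qquad\text{for all }r\in\OO.
\]
\end{prop}

\begin{proof}
Using \eqref{prop:witt}(1), choose $M$ so that $\ol{\omega_N(r)}$ and $\ol{\omega_{N+1}(r)}$ depend only on $r$ modulo $\m^M$. Let $Q=p^{M+N+1}$, and set
\[
\xi=\omega_N\omega_{N+1}-1,\qquad \eta=\xi^{Q-1}\omega_{N+1}-1,\qquad h=\xi^{p^{M+1}}+p\,\eta^{p^M}.
\]
Suppose that $r\equiv p^Nh(r)\bmod\m^M$, and write $\ol\xi,\ol\eta,\ol\omega_i\in\kappa$ for the residues of the values at $r$. Since $x^{p^M}\equiv[\ol x]^{p^M}\bmod\m^M$ for all $x\in\OO$, we have
\[
r\equiv p^N\bigl[\ol\xi^{\,p^{M+1}}\bigr]+p^{N+1}\bigl[\ol\eta^{\,p^M}\bigr]\mod\m^M.
\]
Reading off Witt components gives $\ol\omega_N=\ol\xi^{\,Q}$ and $\ol\omega_{N+1}=\ol\eta^{\,Q}$. The first equation yields
\[
\ol\xi\,\ol\eta=\ol\xi^{\,Q}\ol\omega_{N+1}-\ol\xi=\ol\omega_N\ol\omega_{N+1}-\ol\xi=1.
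\]
The two together then yield $\ol\xi=(\ol\xi\,\ol\eta)^Q-1=0$, a contradiction.
\end{proof}

\section{Free periodic ring spectra}

In this section we show that the stabilizer group acts almost freely on the $E$-homology of a ring spectrum freely generated by a unit. This lets us make constructions over $E$ and descend them to the sphere.

\subsection{The descent spectral sequence}\label{subsec:ss}

The map $\Sph\ra E$ is descendable \cite[Prop.\ 10.10]{Mat16}. Hence every ring spectrum $C$ is the totalization of $E^{\otimes\bullet+1}\otimes C$, and the associated multiplicative spectral sequence has a horizontal vanishing line on a finite page. In particular, the kernel of $\pi_0C\ra E_0^\vee C$ is a nil ideal. If $E_*^\vee C$ is the completion of a free module, the spectral sequence has the form
\[
H_c^s(G;E_t^\vee C)\Longrightarrow\pi_{t-s}C;
\]
see \cite{DH04}, \cite{BH16}. These statements are usually made over $\F_{p^n}$. They pass to $E$, which is the completed union of the unramified extensions of that theory.

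If the groups with $s>0$ are all killed by a single nonzero integer, then every $G$-invariant class of even degree has a power which lifts to $\pi_*C$. This follows from the Leibniz rule and the vanishing line.

\subsection{Functions and points}\label{subsec:points}

Let $A$ be either $\Sph\{x^{\pm1}\}$ or $\Sph\{x^{\pm1},y\}$, where $|x|=2m>0$ and $|y|$ is even. Let $R=E_0^\vee A$. Choose a generator $w$ of $\pi_2E$, and put $t=x/w^m$. Then $R$ is the completion of $T[t^{-1}]$ or of $T[t^{-1}]\otimes_{\OO}T$, and $E_*^\vee A=R[w^{\pm1}]$. The ring $\ol R$ is a polynomial ring over $\kappa$ with one variable inverted, and it is countable. Each $R/\m^jR$ is a discrete $G$-module.

Let $X(L)=\pi_0\Map(A,E_L)$ and $X=X(\kappa)$. A point $a\in X(L)$ gives an $E$-algebra map $E\otimes A\ra E_L$, and hence an evaluation map $R\ra\OO_L$, which we write as $r\mapsto r(a)$. Applying \eqref{thm:cofree} to a free $\TT$-algebra, we find that
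\begin{equation}\label{eq:points}
X(L)\approx\Hom_\kappa(\ol R,L).
\end{equation}
By the uniqueness in \eqref{thm:cofree}, every $\TT$-algebra map $R\ra\OO_L$ is an evaluation map. Note also that $r\in\m R$ if and only if $r(a)\in\m$ for all $a\in X$. With \eqref{prop:witt}(1), this shows that for each operation $\phi$ the map $r\mapsto\ol{\phi(r)}$ from $R$ to $\ol R$ is locally constant.

\begin{prop}\label{prop:stabilizer}
If $g\in S$ fixes a unit in $\pi_{2m}E_L$, then $g^m=1$. Consequently, if $g\in G$ fixes a homomorphism from $\ol R$ to an algebraically closed field, then $g\in S$ and $g^m=1$.
\end{prop}

\begin{proof}
Let $\OO_F\subseteq\OO_D$ be the ring of integers of the field $F=\Q_p(g)$. Its action on the Lie algebra of $\Gamma_0$ makes $L$ an $\OO_F$-algebra, over which $\Gamma_0$ is a formal $\OO_F$-module. Let $\OO'$ be the complete unramified extension of $\OO_F$ with residue field $L$. Formal $\OO_F$-module laws are classified by a polynomial $\OO_F$-algebra \cite[Prop.\ 1.4]{Dri74}, so this formal module lifts to $\OO'$.

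The lift is a deformation of $\Gamma_0$, classified by some $\rho\colon\OO_L\ra\OO'$. The automorphism $g$ extends to it, with derivative $g\in\OO_F\subseteq\OO'$. Thus $\rho$ is fixed by $g$, and $g$ acts on the line $\pi_2E_L\otimes_\rho\OO'$ by the scalar $g^{\pm1}$, the sign depending on conventions. If $g$ fixes a generator of the $m$th tensor power of this line, then $g^m=1$.

An element of $G$ which fixes a homomorphism from $\ol R$ to a field acts trivially on $\kappa$, and so lies in $S$. By \eqref{eq:points} it fixes a point of $X(L)$, and hence the value of $x$ at that point.
\end{proof}

\begin{prop}\label{prop:descent}
Let $U\leq G$ be an open subgroup such that $U\cap S$ has no element $g\neq1$ with $g^m=1$.
\begin{enumerate}
\item We have $H_c^s(U;E_*^\vee A)=0$ for $s>0$.
\item Every $U$-stable coset of a closed ideal of $R$ contains a $U$-invariant element.
\end{enumerate}
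\end{prop}

\begin{proof}
Let $\Lambda=R/\m^jR$, and let $V\leq U$ be open and normal. By \eqref{prop:stabilizer}, $U$ acts freely on geometric points of $\Lambda$. The geometric points of $\Lambda^V$ are the $V$-orbits of those of $\Lambda$, so $U/V$ acts freely on them. Hence $\Lambda^U\subseteq\Lambda^V$ is a Galois extension, and has an element of trace $1$ \cite{CHR65}. It follows that all semilinear $\Lambda^V$-modules are acyclic for $U/V$. Passing to the colimit over $V$, all discrete semilinear $\Lambda$-modules are acyclic for $U$.

Now consider a tower of such modules, with $j$ varying and with surjective transition maps. The kernels are acyclic, so the transition maps are surjective on invariants. By the Milnor sequence, the limit has no higher continuous cohomology. This applies to each $E_t^\vee A$, which proves (1). It also applies to any closed $U$-stable ideal $J=\varprojlim J/(J\cap\m^jR)$, and the vanishing of $H^1_c(U;J)$ proves (2).
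\end{proof}

When $m=1$ we may take $U=G$. In that case $\pi_0A=R^G$.

\section{Profinite \'etale ring spectra}

In this section we describe maps out of the ring spectra that we want to present, and we choose the generator of $E(k,\Gamma)$.

\subsection{Definition and examples}\label{subsec:etale}

For a profinite set $Y$, write $\Cts(Y,-)$ for continuous functions. Call a ring spectrum $B$ \dfn{profinite \'etale} if $E_*^\vee B\approx\Cts(Y,\pi_*E)$ as a $\pi_*E$-algebra, for some $Y$. Then $E\otimes B$ is the Lubin--Tate theory of the perfect $\kappa$-algebra $\Cts(Y,\kappa)$. By its universal property \cite[\S2]{BSY22}, for every $E$-algebra $C$ we have
\begin{equation}\label{eq:maps}
\Map(B,C)\simeq\Hom_\kappa\bigl(\Cts(Y,\kappa),\pi_0C/\m\bigr)=\Cts\bigl(\Spec(\pi_0C/\m),Y\bigr).
\end{equation}
Equivalently, this is the set of Boolean algebra maps from the clopen subsets of $Y$ to the idempotents of $\pi_0C$. In particular $\Map(B,E_L)\simeq Y$ for all $L$.

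There are two standard families of examples \cite{GH04}, \cite{DH04}.
\begin{enumerate}
\item Let $B=E(k,\Gamma)$ with $k$ finite. Then $Y$ is the set of pairs consisting of an embedding $k\ra\kappa$ and an isomorphism of $\Gamma$ with $\Gamma_0$ over $\kappa$. The group $G$ acts transitively on $Y$, and $S$ acts freely. The stabilizer $H$ of a point maps isomorphically onto $\Gal(\kappa/k)$, and that point identifies $\pi_*B$ with $(\pi_*E)^H$.
\item Let $B=\prod_iE_k^{hH_i}$ with the $H_i\leq G_k$ finite. Then $Y=\coprod_iG_k/H_i$, on which $G$ acts through its quotient $G_k=S\rtimes\Gal(k/\F_p)$.
\end{enumerate}

\begin{prop}\label{prop:discrete}
Let $B$ be profinite \'etale, and let $C$ be any ring spectrum. Then $\Map(B,C)$ is discrete, and is the equalizer of
\[
\Map(B,E\otimes C)\rightrightarrows\Map(B,E\otimes E\otimes C).
\]
Two maps $B\ra C$ are equal if their composites with all maps $C\ra E_L$ are equal.
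\end{prop}

\begin{proof}
By \eqref{subsec:ss} and \eqref{eq:maps}, $\Map(B,C)$ is the totalization of a cosimplicial set, which gives the first statement. For the second we may then assume that $C$ is an $E$-algebra. If two maps differ, there is a nonzero direct factor $C'$ of $C$ in which one of them sends some clopen subset to $0$ and the other sends it to $1$. Every nonzero ring spectrum maps to some $E_L$ \cite[Thm.\ D]{BSY22}, and any map $C'\ra E_L$ distinguishes the two.
\end{proof}

\subsection{Embeddings}\label{subsec:embedding}

Let $A$ be as in \eqref{subsec:points}, and let $B$ be profinite \'etale. Call a map $q\colon A\ra B$ an \dfn{embedding} if the induced map $Y\ra X$ is injective. We then regard $Y$ as a compact $G$-stable subset of $X$.

In this situation the image of $\ol R\ra\Cts(Y,\kappa)$ is a subalgebra which separates points, so this map is surjective. Its kernel $\fa$ consists of the elements which vanish on $Y$, and $\Spec\ol R/\fa=Y$. By completeness $R\ra\Cts(Y,\OO)$ is surjective too, and so its kernel surjects onto $\fa$.

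\begin{prop}\label{prop:generator}
For $B=E(k,\Gamma)$ with $k$ finite, there is an embedding $\Sph\{u^{\pm1}\}\ra B$ with $|u|=2$.
\end{prop}

\begin{proof}
Let $H$ be the stabilizer of a point of $Y$, and let $V=(\pi_2E)^H=\pi_2B$. We need a generator $v$ of $V$ whose stabilizer in $G$ is exactly $H$.

By \eqref{prop:stabilizer}, the stabilizer of any generator meets $S$ trivially, and so embeds in $\Gal(\kappa/\F_p)$. Call $g\in G\smallsetminus H$ \emph{bad} if it fixes some generator of $V$. A bad element therefore centralizes $H$, so that it acts on $V$, and it acts nontrivially on $k$.

Let $V_j=V/\m^jV$. A bad element acts semilinearly on each $k$-vector space $\m^iV/\m^{i+1}V$. If that space has dimension $e$, the fixed vectors form a space of dimension at most $e$ over a proper subfield of $k$. Hence a bad element fixes at most $|V_j|^{1/2}$ elements of $V_j$. At least half of the elements of $V_j$ are generators. It thus suffices to find $j$ for which the bad elements induce fewer than $\frac12|V_j|^{1/2}$ automorphisms of $V_j$.

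If $n=1$, then $G$ is abelian and bad elements have finite order in $G/H$. The torsion subgroup of $G/H$ is finite, so any large $j$ will do.

Suppose that $n\geq2$, so that $|V_j|\geq2^{j(j+1)/2}$. Choose $e\geq2$ so that $1+p^e\OO_D$ acts trivially on $\pi_*E/\m^2$. If $g\in S$ acts trivially modulo $\m^i$ with $i\geq2$, then $g-1$ raises the $\m$-adic filtration by $i-1$, so $g^p$ acts trivially modulo $\m^{i+1}$. Every element of $1+p^{e+j}\OO_D$ is a $p^j$th power in $1+p^e\OO_D$, and so acts trivially modulo $\m^j$. As $SH$ has finite index in $G$, the bad elements induce $O(p^{n^2j})$ automorphisms of $V_j$. Again any large $j$ will do.
\end{proof}

\section{Admissible relations}\label{sec:admissible}

In this section we construct the relation. Let $A=\Sph\{u^{\pm1}\}$ with $|u|=2$, and fix an embedding $q\colon A\ra B=E(k,\Gamma)$. We identify $X$ with $\OO^\times$ by means of the function $t=u/w$. The action of $G$ on $X$ preserves congruence modulo each $I_d$. Since $Y$ is compact, it meets only finitely many classes modulo $I_d$.

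\subsection{Tame functions}

Say that $r\in R$ is \dfn{$N$-tame} if
\[
a\equiv a'\bmod I_d\quad\Longrightarrow\quad r(a)\equiv r(a')\bmod I_d
\]
for all $a,a'\in X$ and all $d\geq N$. The $N$-tame functions form a closed $\OO$-subalgebra of $R$ which contains $t^{\pm1}$.

Let $\ol R_N\subset\ol R$ be the subalgebra generated by $t^{-1}$ and the $z_\alpha(t)$ of weight less than $p^N$, where $N\geq1$. By \eqref{subsec:witt}, two points of $X$ give the same homomorphism $\ol R_N\ra\kappa$ exactly when they are congruent modulo $I_N$.

\begin{lemma}\label{lemma:power}
Let $N\geq1$ and $\ol e\in\ol R_N$. There is a lift $e\in R$ of $\ol e$ such that $e^{p^{cN}}$ is $N$-tame. If $\ol e(a)$ is $0$ or $1$, then $e(a)^{p^{cN}}$ is congruent to that same integer modulo $I_N$.
\end{lemma}

\begin{proof}
Take $e$ to be a polynomial over $\OO$ in $t^{-1}$ and the $z_\alpha(t)$ of weight at most $p^{N-1}$. If $a\equiv a'\bmod I_d$ with $d\geq N$, then $e(a)\equiv e(a')\bmod I_{d-N+1}$ by \eqref{prop:witt}(2). Both claims now follow by applying \eqref{prop:witt}(4) repeatedly.
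\end{proof}

\begin{lemma}\label{lemma:interpolate}
Let $N\geq0$, and let $r$ be $N$-tame with $r(Y)\subseteq I_N$. There is a convergent sum $s=\sum_i\lambda_ie_i^p$, with $e_i\in R$, $\lambda_i\in I_N$ and $\lambda_i\ra0$, such that $r-s$ is $N$-tame and vanishes on $Y$.
\end{lemma}

\begin{proof}
Starting from $r_N=r$, we construct $N$-tame functions $r_d$ with $r_d(Y)\subseteq I_d$. Given $r_d$, choose representatives $b_1,\dots,b_l\in Y$ for the classes of $Y$ modulo $I_{d+1}$. By \eqref{lemma:power} there are $(d+1)$-tame $p$th powers $\epsilon_1,\dots,\epsilon_l$ with the following property: if $b\in Y$ lies in the class of $b_j$, then modulo $I_{d+1}$ we have $\epsilon_j(b)\equiv1$ and $\epsilon_i(b)\equiv0$ for $i\neq j$. Put
\[
r_{d+1}=r_d-\sum_ir_d(b_i)\,\epsilon_i.
\]
Each term $r_d(b_i)\epsilon_i$ takes values in $I_d$ and is $(d+1)$-tame, so it is $0$-tame. Thus $r_{d+1}$ is $N$-tame. If $b\in Y$ lies in the class of $b_j$, then $r_{d+1}(b)\equiv r_d(b)-r_d(b_j)\equiv0\bmod I_{d+1}$. The process converges by \eqref{prop:witt}(1).
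\end{proof}

\subsection{Definition of admissible functions}\label{subsec:admissible}

For $N\geq0$, let $\cJ_N$ be the set of $r\in R$ such that $r(a)\in I_d$ whenever $d\geq N$ and $a\in X$ is congruent modulo $I_d$ to a point of $Y$. This is a closed $G$-stable ideal whose elements vanish on $Y$. It contains every $N$-tame function which vanishes on $Y$.

For $b\in Y$, let $K_b\subset R$ be the kernel of evaluation at $b$, and let $\n_b\subset\ol R$ be the corresponding maximal ideal. Let
\[
\cN_b=\{\,r\in R\mid\ol{\phi(r)}\in\n_b^2\text{ for all $\phi$ of positive weight}\,\}.
\]
Just as in \eqref{subsec:witt}, this is an ideal, and $r\equiv r'\bmod\cN_b$ implies $\ol{\phi(r)}\equiv\ol{\phi(r')}\bmod\n_b^2$ for all $\phi$. It is closed by \eqref{subsec:points}, and $g\cN_b=\cN_{gb}$ for $g\in G$. Operations of positive weight preserve $K_b$, so (P2) gives
\begin{equation}\label{eq:nb}
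pK_b+K_b^2\subseteq\cN_b.
\end{equation}

We say that $f\in R$ is \dfn{admissible} if
\[
f\in\cJ_0\qquad\text{and}\qquad f\equiv t/b-1\mod\cN_b\quad\text{for all }b\in Y.
\]
The function $t/b=u/u(b)$ does not depend on the choice of $w$, and $g\in G$ carries it to the corresponding function for $gb$. So the set of admissible functions is $G$-stable. If it is nonempty, it is a coset of the closed ideal $\cJ_0\cap\bigcap_b\cN_b$.

\begin{prop}\label{prop:admissible-exists}
There is a $G$-invariant admissible function.
\end{prop}

\begin{proof}
By \eqref{prop:descent}(2), it suffices to find any admissible function. Apply \eqref{lemma:interpolate} to $r=t$ and $N=0$, and let $f=(t-s)/t$. Then $f\in\cJ_0$. For $b\in Y$ we have $s(b)=b$, so that
\[
s-b=\sum_i\lambda_i\bigl(e_i^p-e_i(b)^p\bigr).
\]
Each term lies in $pK_b+K_b^2$, whence $s-b\in\cN_b$. Modulo $\cN_b$ we therefore have $f\equiv(t-b)/t\equiv(t-b)/b$, since the last two expressions differ by an element of $K_b^2$.
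\end{proof}

\subsection{The zero locus of an admissible function}

For $f\in R$, let $J(f)\subseteq\ol R$ be the ideal generated by all the $\ol{z_\alpha(f)}$.

\begin{prop}\label{prop:local}
Let $f$ be admissible, and let $b\in Y$. Then $J(f)$ generates the maximal ideal of the local ring $\ol R_{\n_b}$. Over this ring, the Koszul complex on the elements $\ol{z_\alpha(f)}$ has no higher homology.
\end{prop}

\begin{proof}
Put $y_\alpha=\ol{z_\alpha(t/b-1)}$. The substitution $t\mapsto t/b-1$ is an automorphism of the free $\TT$-algebra $T$. So the $y_\alpha$ are polynomial generators of $\ol T$, and they generate $\n_b$.

Fix $d\geq1$, and consider only those indices $\alpha$ of weight less than $p^d$. The corresponding $y_\alpha$ generate an ideal $\pp\subset\ol R$ whose zero set in $X$ is the class of $b$ modulo $I_d$. As $\ol R/\pp$ is a polynomial ring over $\kappa$, every element which vanishes on that class lies in $\pp$. Thus $f\in\cJ_0$ implies $\ol{z_\alpha(f)}\in\pp$. The other condition of admissibility now gives
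\[
\ol{z_\alpha(f)}-y_\alpha\in\pp\cap\n_b^2=\n_b\pp.
\]
Hence the finite family $\ol{z_\alpha(f)}$ is obtained from the regular sequence $y_\alpha$ by a matrix which is invertible over $\ol R_{\n_b}$. Both statements follow on passing to the colimit over $d$.
\end{proof}

\begin{prop}\label{prop:dense}
Let $\ol e\in\ol R$ be $G$-invariant and equal to $1$ on $Y$. In the space of $G$-invariant admissible functions, those $f$ for which $J(f)+(\ol e)=\ol R$ form a dense open subset.
\end{prop}

\begin{proof}
An expression for $1$ as an element of $J(f)+(\ol e)$ involves finitely many of the $\ol{z_\alpha(f)}$, and these are locally constant in $f$. So the subset is open.

For density, we first construct a cutoff function. Choose $N_0\geq1$ with $\ol e\in\ol R_{N_0}$. Applying \eqref{lemma:power} to $1-\ol e$, and then \eqref{lemma:interpolate}, we obtain an element of $\cJ_{N_0}$ which lifts a power of $1-\ol e$. All such lifts of this power form a $G$-stable coset of $\cJ_{N_0}\cap\m R$. By \eqref{prop:descent}(2) there is an invariant one, which we call $\chi$.

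Now let $f$ be invariant and admissible. Let $N\geq N_0$, take $h$ and $M$ as in \eqref{prop:no-fixed}, and put
\[
f'=f-p^N\chi^{p^M}h(f).
\]
This is invariant, because $\delta$ commutes with $G$. The correction term lies in $\cJ_{N_0}$, and it takes values in $I_{N_0}$ by \eqref{prop:witt}(3), so it lies in $\cJ_0$. It also lies in $K_b^2\subseteq\cN_b$ for each $b\in Y$. Thus $f'$ is admissible.

Suppose that $a\in X$ and $\ol e(a)=0$. Then $\chi(a)\equiv1\bmod\m$, so $\chi(a)^{p^M}\equiv1\bmod\m^M$. It follows that
\[
f'(a)\equiv f(a)-p^Nh(f(a))\not\equiv0\mod\m^M.
\]
Choose $d$ with $I_d\subseteq\m^M$. Then $f'(a)\notin I_d$ for all such $a$. That is, $\ol e$ and the finitely many $\ol{z_\alpha(f')}$ of weight less than $p^d$ have no common zero in $X$. By \eqref{eq:points} and Hilbert's Nullstellensatz, they generate the unit ideal. Since $f'\equiv f\bmod p^N$ and $N$ is arbitrarily large, this proves density.
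\end{proof}

\begin{prop}\label{prop:relation}
There is a $G$-invariant admissible $f$ with $J(f)=\fa$.
\end{prop}

\begin{proof}
The invariant admissible functions form a nonempty closed subset of the complete metric space $R$. Since $\ol R$ is countable, \eqref{prop:dense} and Baire's theorem give such an $f$ with $J(f)+(\ol e)=\ol R$ for \emph{every} invariant $\ol e$ equal to $1$ on $Y$.

Let $\mathfrak q$ be a maximal ideal of $\ol R$ which does not contain $\fa$. Then $\mathfrak q$ contains an element equal to $1$ on $Y$. The product of the finitely many $G$-translates of that element is an invariant element of $\mathfrak q$ with the same property. Hence $\mathfrak q$ does not contain $J(f)$. So $J(f)$ and $\fa$ both become the unit ideal at $\mathfrak q$. The remaining maximal ideals are the $\n_b$ with $b\in Y$, and at these both ideals become the maximal ideal, by \eqref{prop:local}.
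\end{proof}

\section{Small cell structures}\label{sec:lower}

In this section we rule out cell structures with fewer than four cells.

\begin{lemma}\label{lemma:parity}
A finite cell structure on a nonzero profinite \'etale ring spectrum $B$ has equally many cells of even and of odd dimension.
\end{lemma}

\begin{proof}
Fix a map $B\ra E$. For each stage $C_i$, let $D_i$ be the $E$-module of derivations from $C_i$ to $E$. Thus $\Omega^\infty\Sigma^jD_i$ is the fiber of $\Map(C_i,E\oplus\Sigma^jE)\ra\Map(C_i,E)$. We have $D_0=0$, and the attachment of a $d$-cell gives a fiber sequence $D_{i+1}\ra D_i\ra\Sigma^{1-d}E$. At the last stage, all the spaces $\Omega^\infty\Sigma^jD_i$ are discrete by \eqref{prop:discrete}, so that $D_i=0$. Now take Euler characteristics.
\end{proof}

\begin{prop}\label{prop:lower}
If $p$ is odd, then $B=E(k,\Gamma)$ has no cell structure with fewer than four cells.
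\end{prop}

\begin{proof}
The nontrivial group $\mu=\mu_{p-1}\subset\Z_p^\times$ acts freely on the nonempty set $Y=\pi_0\Map(B,E)$. In particular $B\not\simeq\Sph$. By \eqref{lemma:parity}, it remains to exclude $B\simeq C\mm f$, where $C$ has a single cell of dimension $d$, and $f\in\pi_eC$ with $e\equiv d\bmod2$. In that case there is a fiber sequence
\[
\Map(B,E)\ra\Map(C,E)\ra\Omega^{\infty+e}E,
\]
natural for automorphisms of $E$. Its middle term is a nonempty space of nullhomotopies, and so is a torsor for $\Omega^{\infty+d}E$.

Suppose that $d$ is odd. Then $\Map(C,E)$ is connected, so $Y$ is a torsor for the cokernel of a homomorphism $\pi_{d+1}E\ra\pi_{e+1}E$. This cokernel is a $\Z_{(p)}$-module, and $\mu$ acts affinely on the torsor. So $\mu$ has a fixed point, a contradiction.

Suppose that $d=2l$. Then $Z=\pi_0\Map(C,E)$ is a torsor for $\pi_{2l}E$, and $Y$ is the zero set of the equivariant function $f\colon Z\ra\pi_eE$. The affine action of $\mu$ on $Z$ has a fixed point $a_0$. If $p-1$ divides $l$, this action is trivial, which is impossible. Otherwise $l\neq0$, and $a_0$ is the only fixed point of $\mu$, so it is fixed by all of $\Z_p^\times$. As $a_0\notin Y$, the element $f(a_0)\in\pi_eE$ is nonzero. It is fixed by $\Z_p^\times$, so $e=0$.

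The point $a_0$ gives an equivalence $E\otimes C\simeq E\otimes\Sph\{z\}$ with $|z|=2l$, which is $\Z_p^\times$-equivariant on homotopy groups. Decompose the image of $f$ as a convergent sum $\sum f_m$ according to weight. Each $f_m$ is invariant under $\Z_p^\times$. Hence $f_m(\lambda^lv)=f_m(v)$ for all $v\in\pi_{2l}E$ and $\lambda\in\Z_p^\times$. By (P2), the function $i\mapsto f_m(iv)$ is polynomial in the integer $i\geq0$. It takes the value $f_m(v)$ infinitely often, so it is constant. For $m>0$ it vanishes at $i=0$, and therefore $f_m(v)=0$. Thus $f$ is constant on $Z$, with value $f(a_0)\neq0$. So $Y$ is empty, a contradiction.
\end{proof}

\section{The cell structure of Morava $E$-theory}

It remains to pass from the algebra of \S\ref{sec:admissible} to an equivalence of ring spectra.

\subsection{Proof of the main theorem}\label{subsec:proof}

Choose an embedding $q\colon A=\Sph\{u^{\pm1}\}\ra B=E(k,\Gamma)$ by \eqref{prop:generator}, and let $f\in R^G=\pi_0A$ be as in \eqref{prop:relation}. The function $f$ vanishes on $Y$, and each point of $Y$ induces an injection $\pi_0B\ra\OO$. So $q(f)=0$, and $q$ extends to a map $A\mm f\ra B$.

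Let $E/\m$ be the $E$-module obtained by coning off $p,u_1,\dots,u_{n-1}$. It suffices to show that our map becomes an equivalence after smashing with $E/\m$. We have
\[
E/\m\otimes(A\mm f)\simeq(E\otimes A)\otimes_{E\{z\}}E/\m,
\]
where $z$ has degree $0$, and maps to $f$ on the left and to $0$ on the right. The sequence $p,u_1,\dots,u_{n-1}$ is regular on both $R$ and $\pi_0E\{z\}$. The K\"unneth spectral sequence therefore has $E_2$-term
\[
\Tor_*^{\ol T}(\ol R,\kappa)[w^{\pm1}],
\]
where $z_\alpha\in\ol T$ acts on $\ol R$ by $\ol{z_\alpha(f)}$. This is the homology of the Koszul complex on these elements. It is supported on the zero locus of $J(f)=\fa$, which is $Y$. By \eqref{prop:local} it vanishes in positive homological degrees. Thus
\[
\pi_*\bigl(E/\m\otimes(A\mm f)\bigr)\approx(\ol R/\fa)[w^{\pm1}],
\]
and this maps isomorphically to $\pi_*(E/\m\otimes B)=\Cts(Y,\kappa)[w^{\pm1}]$ by \eqref{subsec:embedding}.

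Hence $B\simeq A\mm f$, which has four cells by \eqref{exam:unit}. The last assertion of the theorem is \eqref{prop:lower}. \qed

\section{Higher real $K$-theories}\label{sec:eo}

In this section we prove \eqref{thm:eo}. The action on $\ol R$ now has finite stabilizers, so we only cut out $Y$ as a set. This exhibits $B$ as a retract of a ring spectrum with five cells, and three more cells then suffice.

Let $B=\prod_iE_k^{hH_i}$ be as in the theorem, and let $j$ be the common order of the groups $H_i\cap\Z_p^\times$.

\begin{lemma}\label{lemma:eo-embedding}
There is an embedding $q\colon A=\Sph\{x^{\pm1},y\}\ra B$, with $|x|=2m>0$ and $|y|=2j$.
\end{lemma}

\begin{proof}
The product of the $H_i$-translates of a generator of $\pi_2E_k$ is an invariant unit. By \eqref{subsec:ss}, a power of it lifts to $\pi_*E_k^{hH_i}$. So $B$ has a unit $x$ of some degree $2m>0$.

By \eqref{prop:stabilizer}, for $b\in Y$ the stabilizer of $b(x)$ in $S$ has finite exponent. It is therefore finite, since $S$ has a torsion-free open subgroup. As $Y$ has finitely many $S$-orbits, the pairs $b\neq b'$ in $Y$ with $b(x)=b'(x)$ form finitely many $G$-orbits. For each such pair, the classes $y\in\pi_{2j}B$ with $b(y)=b'(y)$ form a subgroup with torsion-free quotient. A rational vector space is not a finite union of proper subspaces, so it suffices to show that each of these subgroups is proper.

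We may take $b$ to be the standard point of the $i$th factor. Recall that the kernel of the action of $G_k$ on $\pi_0E_k$ is $\Z_p^\times$, the automorphism group of the universal deformation. The group $H_i\cap\Z_p^\times$ acts trivially on $\pi_{2j}E_k$, so Hilbert's Theorem 90 shows that $V=(\pi_{2j}E_k)^{H_i}$ is nonzero. Using the transfer, we see that $|H_i|V$ lies in the image of $\pi_{2j}E_k^{hH_i}$. This settles the case where $b'$ belongs to another factor.

Suppose instead that $b'=gb$ with $g\in G_k$, and that the subgroup is not proper. Then $g$ fixes $V$ pointwise. Since $V$ is a nonzero torsion-free module over $(\pi_0E_k)^{H_i}$, the element $g$ fixes this ring as well. By Galois theory $g=\lambda h$, with $\lambda\in\Z_p^\times$ and $h\in H_i$. Then $\lambda$ fixes $V$, so $\lambda^j=1$. The roots of unity in $\Z_p$ form a cyclic group, so $\lambda\in H_i$. Thus $b'=b$, a contradiction.
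\end{proof}

Fix such an embedding, and keep the notation of \eqref{subsec:points} and \eqref{subsec:embedding}.

\begin{lemma}\label{lemma:eo-equation}
There is a class $f\in\pi_0A$ with $q(f)=0$ and with the following property: if $a\in X(L)$ and $f(a)=0$, then the homomorphism $\ol R\ra L$ given by $a$ vanishes on $\fa$.
\end{lemma}

\begin{proof}
Choose an open normal subgroup $U\leq G$ with $U\cap S$ torsion-free. Let $K$ be the kernel of $R\ra\Cts(Y,\OO)$. By \eqref{prop:descent}(2), each element of $\fa^G$ lifts to $K^U$. Taking the product over $G/U$, we see that a power of it lifts to $K^G$. Since $\fa^G$ is countable, we may list such lifts as $f_1,f_2,\ldots\in K^G$. Put
\[
f_\infty=\sum_{i\geq1}p^{2^{i-1}}f_i^{2^i}\in K^G.
\]
Let $a\in X(L)$. If the $i$th term is nonzero at $a$, then its $p$-adic valuation in the factorial ring $\OO_L$ is an odd multiple of $2^{i-1}$. These valuations are distinct. So $f_\infty(a)=0$ implies that $f_i(a)=0$ for all $i$, and hence that $\fa^G$ vanishes at $a$. Each element of $\fa$ is a root of the monic polynomial whose roots are its $G$-translates, and the other coefficients of that polynomial lie in $\fa^G$. So $\fa$ vanishes at $a$.

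By \eqref{prop:descent}(1), the groups $H_c^s(G;E_*^\vee A)$ with $s>0$ are killed by $[G:U]$. By \eqref{subsec:ss}, a power of $f_\infty$ lifts to $\pi_0A$, and the image of the lift in $\pi_0B$ is nilpotent. Let $f$ be a sufficiently high power of the lift.
\end{proof}

Let $A_1=A\mm f$, and extend $q$ to a map $q_1\colon A_1\ra B$.

\begin{prop}\label{prop:retract}
The map $q_1$ has a section $s\colon B\ra A_1$.
\end{prop}

\begin{proof}
Let $C=E\otimes A_1$. By \eqref{thm:cofree}, any $\kappa$-algebra map $\pi_0C/\m\ra L$ lifts to a $\TT$-algebra map $\pi_0C\ra\OO_L$. Its restriction to $R$ is evaluation at a point $a\in X(L)$ with $f(a)=0$. By \eqref{lemma:eo-equation}, the continuous map $\Spec(\pi_0C/\m)\ra\Spec\ol R$ therefore lands in $Y$. By \eqref{eq:maps} it defines a map $s'\colon B\ra C$.

We claim that for every map $e\colon C\ra E_L$ we have
\begin{equation}\label{eq:section}
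e\circ s'\circ q\simeq e|_A.
\end{equation}
After composing with an automorphism of $E_L$, we may assume that $e$ is a map of $E$-algebras. By the construction of $s'$, the two sides then give the same homomorphism $\ol R\ra L$, so they agree by \eqref{eq:points}.

Since $q$ is an embedding, \eqref{eq:section} shows that $e\circ s'$ depends only on $e|_A$. Hence the two maps $B\ra E\otimes E\otimes A_1$ obtained from $s'$ agree after composition with any map to an $E_L$. By \eqref{prop:discrete} they are equal, and $s'$ descends to a map $s\colon B\ra A_1$.

Given $b\colon B\ra E_L$, apply \eqref{eq:section} to the $E$-algebra map extending $bq_1$. We get $bq_1sq\simeq bq$, and so $bq_1s=b$. Thus $q_1s=\id$, by \eqref{prop:discrete} again.
\end{proof}

\begin{proof}[Proof of \eqref{thm:eo}]
Let $B'$ be the coequalizer of the two maps $\id,sq_1\colon A_1\ra A_1$. For a ring spectrum $C$, consider the space of data
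\[
\varphi\colon A_1\ra C,\qquad\psi\colon B\ra C,\qquad\psi\simeq\varphi s,\qquad\varphi\simeq\psi q_1.
\]
Eliminating $\psi$ identifies this space with $\Map(B',C)$. Eliminating $\varphi$, and using $q_1s\simeq\id$, identifies it with the free loop space of $\Map(B,C)$. That mapping space is discrete by \eqref{prop:discrete}, and so $B'\simeq B$.

The map $A_1\ra B'$ is a cobase change of the multiplication map of $A_1$, which factors as
\[
A_1\otimes A_1\ra A_1\otimes_AA_1\ra A_1.
\]
The first map attaches two cells, along $x\otimes1-1\otimes x$ and $y\otimes1-1\otimes y$. Since $f$ is null in $A_1$, the middle term is a free $A_1$-algebra on a class $z$ of degree $1$. If $z$ maps to $z_0\in\pi_1A_1$, then the second map attaches one cell along $z-z_0$. The ring spectrum $A$ has four cells and $A_1$ has five, so $B$ has eight.

Finally, for a sufficiently large finite field $k$, the spectrum $L_{K(2)}\TMF$ is a finite product $\prod_iE_k^{hH_i}$ \cite[\S4]{Beh14}. Here $H_i$ is the group of automorphisms of a pair consisting of $k$ and a supersingular elliptic curve over $k$. Each $H_i$ meets $\Z_p^\times$ in $\{\pm1\}$, so the theorem applies.
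\end{proof}

\end{document}
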